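\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[Nonlinear instability for black holes]{Nonlinear instability for Kerr
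black holes with a massive field and for black strings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show by a bootstrap argument that a growing mode of a Kerr black hole or
black string produces nonlinear instability. Every rotating subextremal Kerr
black hole is then shown to be nonlinearly unstable for the
Einstein--Klein--Gordon equations, for every positive mass of the field. The
Gregory--Laflamme instability is established for the full vacuum Einstein
equations.
\end{abstract}

\maketitle

\section{Introduction}

Two instabilities have a central place in the theory of black holes. The first
is the ``black hole bomb''. A wave can extract energy from a rotating black
hole, and it grows if it is reflected back \cite{PT}. A mass term supplies the
reflection, and so the Kerr solution has been expected since
\cite{DDR,ZE,Det} to be unstable in the presence of a massive scalar field.
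This is in contrast with the stability of Kerr in vacuum, for which see e.g.\
\cite{KS}. The second is the instability of the black string, the product of a
Schwarzschild black hole and a long circle, which was found numerically by
Gregory and Laflamme \cite{GL}. The nonlinear evolution has been simulated for
a massive vector field in \cite{EP} and for the string in \cite{LP}.

Both effects have been confirmed rigorously at the linear level.
Shlapentokh-Rothman \cite{SR} constructed growing modes of the Klein--Gordon
equation on each rotating subextremal Kerr space-time, for an open family of
masses. Collingbourne \cite{Col} constructed the growing mode of the black
string; see also the energy criterion of Hollands and Wald \cite{HW}. For the
nonlinear equations, Chodosh and Shlapentokh-Rothman \cite{CS} found
time-periodic solutions bifurcating from Kerr at special masses. These rule out
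asymptotic stability, but they stay close to Kerr for all time. The data
violating a local Penrose inequality studied in \cite{FMR} are likewise
evidence against convergence to a nearby string. We know of no proof, in either
problem, that arbitrarily small perturbations grow to a fixed size.

In this paper we give such a proof for both problems. For Kerr the result holds
for all rotation parameters $0<|a|<M$ and \emph{all} field masses $\mu>0$. This
requires an extension of the linear theorem of \cite{SR} to every mass, which
we also prove.

Our starting point is the bootstrap argument of Friedlander, Pavlovi\'c and
Shvydkoy \cite{FPS} for the Navier--Stokes equations, which has antecedents in
\cite{GS}. One follows a growing mode, controls the remainder in an auxiliary
strong norm on a maximal time interval, and reads off the instability from a
weaker quantity once the mode has reached a fixed size. That argument uses
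parabolic smoothing and the maximality of the growth rate. Neither is available
here, and the data must in addition satisfy the constraint equations. We
therefore run the bootstrap around an approximate solution of high order, as
Grenier \cite{Gre} did for the Euler equations, and we start it at $t=-\infty$,
as in \cite{DM}. Solutions of the Einstein equations have been constructed from
infinite time in \cite{DHR,Hin}, and we take from \cite{Hin} the way in which
the gauge condition is recovered. Our fixed frequency estimate is a version of
the red-shift arguments of \cite{DR,Vas,War}. The step that lets us dispense
with any mode stability theorem is Lemma \ref{L:solve}: the linearized Einstein
equations can be solved at every growing frequency, even if there are other
growing modes, physical or not.

\section{Notation and Formulation}

Let $d\in\{0,1\}$ and $\mu\geq0$. The Einstein--Klein--Gordon equations for a
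Lorentzian metric $g$ and a real function $\Phi$ in dimension $4+d$ are
\begin{subequations}\label{EKG}
\begin{align}
\cE(g,\Phi)&:=\Ric(g)-d\Phi\otimes d\Phi-\frac{\mu^2}{2+d}\Phi^2g=0,\\
\cK(g,\Phi)&:=\Box_g\Phi-\mu^2\Phi=0.
\end{align}
\end{subequations}
For $\Phi=0$ they are the vacuum equations. Put
$\beta_gS=\dv_g(S-\frac12g\tr_gS)$ and
$(\delta_g^*\xi)_{ab}=\frac12(\nabla_a\xi_b+\nabla_b\xi_a)$. For all $(g,\Phi)$
the Bianchi identity gives
\begin{equation}\label{bianchi}
\beta_g\cE(g,\Phi)=-\cK(g,\Phi)\,d\Phi.
\end{equation}

Fix $|a|<M$ and let
\[
\Delta=r^2-2Mr+a^2,\qquad \varrho^2=r^2+a^2\cos^2\theta,\qquad
r_+=M+\sqrt{M^2-a^2}.
\]
Let $(v,r,\theta,\varphi)$ be the ingoing Kerr coordinates and set $t=v-r$. The
background $g_0$ is the Kerr metric if $d=0$, and its product with the circle
$z\in\R/2\pi R\mathbb{Z}$ if $d=1$. In the coordinates $(t,r,\theta,\varphi,z)$,
\begin{equation}\label{kerr}
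\varrho^2g_0^{-1}=-(\varrho^2+2Mr)\p_t^2+4Mr\,\p_t\p_r+\Delta\p_r^2
+2a\,\p_r\p_\varphi+g_{S^2}^{-1}+\varrho^2\p_z^2,
\end{equation}
where everything involving $z$ is omitted if $d=0$. We fix $r_0\in(M,r_+)$ and
let $X$ be the set $\{r\geq r_0\}\subset\R^3$, multiplied by the circle if
$d=1$. The slices $\{t\}\times X$ are spacelike, asymptotically flat, and cross
the future horizon $r=r_+$. The boundary $r=r_0$ is spacelike, and future
directed causal curves can only leave through it. All this remains true for
metrics uniformly close to $g_0$. For such a metric a slab $[t_1,t_2]\times X$
is thus part of the Cauchy development of its initial slice.

Tensors are identified with their Cartesian components. Those of $g_0$ differ
from the flat ones by a symbol of order $-1$ in $r$. We write
\[
\|u(t)\|_{k,\ell}=\sum_{j\leq k}\|r^\ell\p_t^ju(t)\|_{H^{k-j}(X)}.
\]
By $\cS$ we denote the complex tensor fields independent of $t$ for which all
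these norms are finite. A field lies in the \emph{sector}
$(m,n)\in\mathbb{Z}^2$ if the Lie derivatives along $\p_\varphi$ and $\p_z$ act
on it as $im$ and $in/R$.

Operators without a subscript refer to $g_0$. Since $\Ric(g_0)=0$, the
linearized Ricci operator satisfies
\begin{equation}\label{lin}
\Ric'h=-\tfrac12Lh+\delta^*\beta h,\qquad \beta Lh=\Box\beta h,
\end{equation}
where $(Lh)_{ab}=\Box h_{ab}+2R_{acbd}h^{cd}$. A \emph{growing mode} is a pair
$e^{st}(H,\psi)$, with $\lambda=\re s>0$ and with $H,\psi\in\cS$ in a common
sector, such that
\[
\Ric'(e^{st}H)=0,\qquad(\Box-\mu^2)(e^{st}\psi)=0.
\]

A meaningful instability cannot be removable by a change of coordinates or of
the parameters of the black hole. We therefore measure it by a scalar
invariant. If $d=0$ we put $\cD=|\Phi|$. If $d=1$ we order by decreasing
modulus the ten eigenvalues of the curvature operator of $g$ on two-forms, and
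let $\cD$ be the modulus of the seventh. Then $\cD$ vanishes identically on
every Kerr solution in the first case. In the second it vanishes on every local
product of a four-dimensional space-time with a line, because the rank is then
at most six. This covers all rotating and boosted uniform strings.

\begin{definition}\label{D:unst}
The solution $(g_0,0)$ is \emph{nonlinearly unstable} if for every $\eta>0$ and
$r_*\geq3M$ there are $\delta>0$, a point $x_0\in X$ with $r(x_0)>r_*$, and
smooth solutions $(g_i,\Phi_i)$ of \eqref{EKG} on $[0,T_i]\times X$ such that
\begin{enumerate}
\item[(i)] $\|(g_i-g_0,\Phi_i)(0)\|_{k,\ell}\to0$ as $i\to\infty$, for all
$k,\ell$;
\item[(ii)] $\|(g_i-g_0,\Phi_i)(t)\|_{5,0}\leq\eta$ for $0\leq t\leq T_i$;
\item[(iii)] $\cD[g_i,\Phi_i](T_i,x_0)\geq\delta$ for all $i$.
\end{enumerate}
\end{definition}

For small $\eta$, condition (ii) ensures that the line $x=x_0$ is the world
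line of an observer who stays far from the black hole. Loss of existence is not
counted as instability. Our main results are the following.

\begin{theorem}\label{T:kerr}
Let $d=0$, $0<|a|<M$ and $\mu>0$. Then the Kerr black hole is a nonlinearly
unstable solution of the Einstein--Klein--Gordon equations.
\end{theorem}

\begin{theorem}\label{T:string}
Let $d=1$, $a=0$ and $R>4M$. Then the black string is a nonlinearly unstable
solution of the vacuum Einstein equations; that is, Definition \ref{D:unst}
holds with $\Phi_i=0$.
\end{theorem}

Both rest on a general statement, which is proved in Section \ref{S:gen}.

\begin{theorem}\label{T:gen}
For every growing mode $e^{st}(H,\psi)$ there are $T_0\in\R$ and a smooth
solution of \eqref{EKG} on $(-\infty,T_0]\times X$ such that, for all $k,\ell$,
\begin{equation}\label{asym}
\big\|(g-g_0,\Phi)(t)-\re\big(e^{st}(H,\psi)\big)\big\|_{k,\ell}
\leq C_{k,\ell}\,e^{3\lambda t/2}.
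\end{equation}
If $\psi=0$, one can take $\Phi=0$.
\end{theorem}

We shall use the standard energy estimate in the following form. Let
$E_{k,\ell}(t)=\|r^\ell u(t)\|_{H^{k+1}}+\|r^\ell\p_tu(t)\|_{H^k}$. Consider a
system
\begin{equation}\label{qlw}
(\gamma+h)^{ab}\p_a\p_bu=\cN(t,x,u,\p u)+F,
\end{equation}
where $\gamma$ is a given metric, $h$ is either zero or a symmetric tensor
formed by some of the components of $u$, and upper indices denote the inverse.
Assume that $\cN(t,x,0,0)=0$, that all derivatives of $\gamma$ are bounded, and
that all derivatives of $\cN$ are bounded for bounded $(u,\p u)$.

\begin{proposition}\label{P:energy}
There is $\eta_0>0$ with the following property. Let $|\gamma-g_0|\leq\eta_0$
and $|F|\leq1$, and let $F$ and the data be smooth with all weighted norms
finite. Then the forward Cauchy problem for \eqref{qlw} on $X$ has a unique
smooth solution, which continues as long as $E_{4,0}\leq\eta_0$. On such an
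interval, for all $k,\ell$ and $t_1\leq t$,
\begin{equation}\label{energy}
E_{k,\ell}(t)\leq Ce^{C(t-t_1)}E_{k,\ell}(t_1)
+C\int_{t_1}^te^{C(t-t')}\|F(t')\|_{k,\ell}\,dt'.
\end{equation}
The constant $C$ depends only on $k,\ell$ and the bounds for $\gamma$ and
$\cN$. For linear equations no smallness of $u$ or $F$ is needed.
\end{proposition}

\begin{proof}
Local existence follows from the theory on the whole space
\cite[\S6.4]{Hor}, by extension across $r=r_0$ and finite speed of propagation.
To get \eqref{energy}, divide by the coefficient of $\p_t^2$, commute with
$r^\ell\p_x^\alpha$, and use the energy current of the future normal to the
slices. The flux through $r=r_0$ is nonnegative, since this is a spacelike
future boundary. As $\dim X\leq4$, the norm $E_{4,0}$ controls $u$ in $C^2_x$
and $\p_tu$ in $C^1_x$. Moser's inequalities, applied on unit balls and summed
with the weight, bound the commutators and $\cN$ by $CE_{k,\ell}$. Gronwall's
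inequality concludes the proof.
\end{proof}

\section{From modes to solutions}\label{S:gen}

In this section we prove Theorem \ref{T:gen}. For a differential operator $P$
with coefficients independent of $t$ we write $\hat P(s)=e^{-st}Pe^{st}$,
acting on fields independent of $t$.

\subsection{Estimates at fixed frequency}
Throughout this subsection we fix a sector, to which all fields belong, and a
number $s_0$ with $\re s_0>0$. Let $\cS[[\sigma]]$ be the formal power series
in $\sigma$ with coefficients in $\cS$. Let $\cS((\sigma))$ be the formal
Laurent series with finitely many negative powers.

\begin{lemma}\label{L:fred}
Let $P$ be $\Box-\mu^2$ on functions, $\Box$ on one-forms, or $L$ on symmetric
tensors. Then $\hat P(s_0+\sigma)$ is bijective on $\cS((\sigma))$.
\end{lemma}

\begin{proof}
On our sector, $\p_z$ acts on Cartesian components as a constant and
$\p_\varphi$ as a constant matrix. We use this to rewrite the terms
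$2a\p_r\p_\varphi$ and $\varrho^2\p_z^2$ that come from \eqref{kerr}. We obtain
\begin{equation}\label{red}
\varrho^2\hat P(s)=\Delta\p_r^2+\Delta_{S^2}+(A+4Mrs)\p_r+B\cdot\nabla_{S^2}+C(s),
\end{equation}
with smooth matrix coefficients, of which $A$ and $B$ do not depend on $s$. The
right side is elliptic for $r>r_+$. After division by $\varrho^2$ it equals
$\Delta_{\R^3}-s^2-\mu_*^2$, for some $\mu_*\geq0$, up to an operator whose
coefficients are $O(1/r)$ with all derivatives. Conjugation by $r^\ell$
preserves this description, so the argument below applies with any weight.

We claim that there is $k_0$, independent of $s$, such that for $k\geq k_0$,
$\re s>0$ and $u\in\cS$,
\begin{equation}\label{semi}
\|u\|_{H^{k+1}}\leq C\big(\|\hat P(s)u\|_{H^k}+\|u\|_{H^k(r\leq r')}\big),
\end{equation}
where $C$ and $r'$ depend on $k$ and $s$.

Suppose first that $u$ is supported in $r\leq r_++2$. Put
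$f=\varrho^2\hat P(s)u$ and $u_k=\p_r^ku$. Up to terms containing at most $k$
derivatives of $u$,
\[
\Delta\p_r^2u_k+\Delta_{S^2}u_k+(A+4Mrs+k\Delta')\p_ru_k+B\cdot\nabla_{S^2}u_k
=\p_r^kf.
\]
Pair this with $e^r\p_ru_k$, take the real part, and integrate against
$dr\,dS^2$. The left side becomes
\begin{multline*}
\int e^r\Big[\big((k-\tfrac12)\Delta'-\tfrac12\Delta+4Mr\re s\big)|\p_ru_k|^2
+\tfrac12|\nabla_{S^2}u_k|^2\\
+\re\langle A\p_ru_k+B\cdot\nabla_{S^2}u_k,\p_ru_k\rangle\Big]
+\frac{e^{r_0}}2\int_{r=r_0}\big(|\nabla_{S^2}u_k|^2-\Delta|\p_ru_k|^2\big).
\end{multline*}
The boundary term is nonnegative because $\Delta(r_0)<0$. Since
$\Delta'\geq2(r_0-M)>0$, the first integrand is positive definite for
$k\geq k_0$. Hence $\|u_k\|_{H^1}\lesssim\|f\|_{H^k}+\|u\|_{H^k}$. Next, solve
\eqref{red} for $\Delta_{S^2}u$ and use elliptic regularity on $S^2$. For
$2\leq j\leq k+1$ this gives
\[
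\|\p_r^{k+1-j}u\|_{L^2_rH^j(S^2)}\lesssim
\|\p_r^{k+3-j}u\|_{L^2_rH^{j-2}(S^2)}+\|f\|_{H^{k-1}}+\|u\|_{H^k}.
\]
Induction on $j$ proves \eqref{semi} for such $u$.

For general $u$, uniform ellipticity gives
\[
\|u\|_{H^{k+1}(r\geq r_++1)}\lesssim\|\hat P(s)u\|_{H^{k-1}}+\|u\|_{L^2}.
\]
This also controls the commutator produced by cutting $u$ off in
$r_++1\leq r\leq r_++2$. Finally $s^2+\mu_*^2\notin(-\infty,0]$, so
$\Delta_{\R^3}-s^2-\mu_*^2:H^2\to L^2$ is invertible. Applying this to $u$ cut
off to large $r$, and absorbing the terms $O(1/r)$, we get
$\|u\|_{L^2}\lesssim\|\hat P(s)u\|_{L^2}+\|u\|_{H^1(r\leq r')}$. This proves
\eqref{semi}.

Let $\cX^k\subset H^{k+1}$ be the closure of $\cS$ in the norm
$\|u\|_{H^{k+1}}+\|\hat P(0)u\|_{H^k}$. It contains $H^{k+2}$. The operator
$\hat P(s)-\hat P(0)$ is of first order, so $\hat P(s):\cX^k\to H^k$ is a
holomorphic family of bounded operators. By \eqref{semi} and Rellich's theorem
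it has finite dimensional kernel and closed range for $\re s>0$.

For large real $s$ it is invertible. Indeed, if $\hat P(s)u=0$ then $e^{st}u$
solves the homogeneous equation, and \eqref{energy} forces $u=0$. Given
$f\in H^{k+1}$, solve $Pu=0$ with $u(0)=0$ and $g_0^{tt}\p_tu(0)=f$. By
\eqref{energy} the Laplace transform of $u$ lies in $H^{k+2}$ for large $s$,
and $\hat P(s)$ maps it to $f$. So the range is dense as well as closed.

The index of a semi-Fredholm operator is locally constant
\cite[Ch.~IV, \S5]{Kato}. Therefore $\hat P(s)$ is Fredholm of index zero on
$\re s>0$, and its inverse is meromorphic there by the analytic Fredholm
theorem. The inverses obtained for different $k$ and different weights are
restrictions of the one for $k=k_0$ without weight. Hence the Laurent
coefficients of the latter at $s_0$ map $\cS$ to $\cS$. This Laurent series is
a two-sided inverse of $\hat P(s_0+\sigma)$ on $\cS((\sigma))$.
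\end{proof}

\begin{lemma}\label{L:div}
The operator $\hat\beta(s_0+\sigma)$ maps the symmetric tensors in
$\cS[[\sigma]]$ onto the one-forms in $\cS[[\sigma]]$.
\end{lemma}

\begin{proof}
By recursion on the power of $\sigma$, it is enough to show that
$\hat\beta(s_0)$ is onto on $\cS$. The map $S\mapsto S-\frac12g_0\tr S$ is
invertible, so we may replace $\beta$ by $\dv$.

The ingoing principal null field $N=\p_r-\p_t$ satisfies $\nabla_NN=0$. Thus
for $S=N\otimes\xi+\xi\otimes N+fN\otimes N$ we have
\[
\dv S=\nabla_N\xi+\nabla_\xi N+(\dv N)\xi+\big(Nf+f\dv N+\dv\xi\big)N.
\]
To solve $\dv S=e^{s_0t}w$ it suffices to solve, in turn,
\[
\nabla_N\xi+\nabla_\xi N+(\dv N)\xi=e^{s_0t}w,\qquad Nf+f\dv N=-\dv\xi.
\]
After removal of the factor $e^{s_0t}$, each is an ordinary differential
equation $(\p_r-s_0+\mathcal{A})y=y_0$ along rays. Here $\mathcal{A}=O(1/r)$,
together with all its derivatives along $r\p_r$ and rotations. The propagator
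from $r'$ to $r\leq r'$ is bounded by $e^{-\re s_0(r'-r)}(r'/r)^C$. So
integration from infinity gives a unique rapidly decreasing solution.
Differentiating the equation shows that this solution lies in $\cS$ when $y_0$
does. By uniqueness it lies in the same sector.
\end{proof}

Let $\cP(s_0)$ be the space of finite sums $\sum_jt^je^{s_0t}f_j$ with
$f_j\in\cS$.

\begin{lemma}\label{L:solve}
The operator $\Box-\mu^2$ maps the functions in $\cP(s_0)$ onto themselves. If
$T\in\cP(s_0)$ is a symmetric tensor with $\beta T=0$, then $\Ric'h=T$ for some
$h\in\cP(s_0)$.
\end{lemma}

\begin{proof}
For $F=\sum F_j\sigma^j\in\cS((\sigma))$ let $\res F$ be the coefficient of
$\sigma^{-1}$ in $e^{(s_0+\sigma)t}F$, that is,
\[
\res F=e^{s_0t}\sum_{j\geq0}\frac{t^j}{j!}F_{-j-1}.
\]
This map is onto $\cP(s_0)$, its kernel is $\cS[[\sigma]]$, and
$P\res F=\res\hat PF$, where hats are evaluated at $s_0+\sigma$. The first
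assertion now follows from Lemma \ref{L:fred}.

For the second, write $T=\res F$. Since $\beta T=0$, we have
$\hat\beta F\in\cS[[\sigma]]$. By Lemma \ref{L:div} we can subtract a power
series from $F$ so that $\hat\beta F=0$, and this does not change $T$. Put
$W=-2\hat L^{-1}F$. By \eqref{lin},
$\hat\Box\hat\beta W=\hat\beta\hat LW=0$. Lemma \ref{L:fred} for one-forms
gives $\hat\beta W=0$. Hence $h=\res W$ satisfies $\beta h=0$ and
$-\frac12Lh=T$, so that $\Ric'h=T$.
\end{proof}

\subsection{Construction of approximate solutions}
We call a field $F$, defined for all sufficiently negative $t$,
\emph{negligible} if $\|F(t)\|_{k,\ell}=O(e^{Nt})$ as $t\to-\infty$ for all
$k,\ell,N$. Let $U_1=\re(e^{st}(H,\psi))$.

\begin{lemma}\label{L:appr}
There is a smooth pair $(g_*,\Phi_*)$ which satisfies \eqref{asym} for $t\leq0$
and for which $\cE(g_*,\Phi_*)$ and $\cK(g_*,\Phi_*)$ are negligible. If
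$\psi=0$, then $\Phi_*=0$.
\end{lemma}

\begin{proof}
Let $\cP_j$ be the space of real finite sums of terms $t^pe^{s't}f$, where
$\re s'=j\lambda$ and $f\in\cS$ lies in some sector. These spaces are preserved
by $\nabla$ and by contraction with $g_0^{-1}$ and the curvature. A product of
elements of $\cP_i$ and $\cP_j$ lies in $\cP_{i+j}$. We have $U_1\in\cP_1$.

Suppose that $U_j\in\cP_j$, $j\leq J$, have been found so that the Taylor series
in $\epsilon$ of
\[
(\cE,\cK)\Big((g_0,0)+\sum_{j\leq J}\epsilon^jU_j\Big)
\]
vanishes through order $J$. For $J=1$ this is the definition of a mode. The
coefficient $(\cE_{J+1},\cK_{J+1})$ of $\epsilon^{J+1}$ belongs to $\cP_{J+1}$.
The right side of \eqref{bianchi} is $O(\epsilon^{J+2})$, and therefore
$\beta\cE_{J+1}=0$. By linear independence the same holds for the part of
$\cE_{J+1}$ with given $s'$ and given sector. We apply Lemma \ref{L:solve} to
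each part and take the real part of the sum. This gives
$U_{J+1}=(h,\phi)\in\cP_{J+1}$ with
\[
\Ric'h=-\cE_{J+1},\qquad(\Box-\mu^2)\phi=-\cK_{J+1},
\]
which completes the induction. If $\psi=0$ we take $\phi=0$ at every step.

Each norm of $U_j$ is bounded by $e^{j\lambda t}$ times a polynomial in $t$. So
by Taylor's formula the residual of $(g_0,0)+\sum_{j\leq J}U_j$ is
$O(e^{J\lambda t})$ in every norm as $t\to-\infty$. Let $\chi$ be smooth, equal
to $1$ for $t\leq-1$ and to $0$ for $t\geq0$. Choose $\tau_j\to\infty$ so fast
that $\|\chi(\cdot+\tau_j)U_j\|_{j,j}\leq2^{-j}e^{(j-1)\lambda t}$, and set
\[
(g_*,\Phi_*)=(g_0,0)+U_1+\sum_{j\geq2}\chi(t+\tau_j)U_j.
\]
For every $J$ this differs from the $J$th partial sum by
$O(e^{(J+1/2)\lambda t})$ in every norm. The lemma follows.
\end{proof}

\subsection{Bootstrap argument}
Define the gauge one-form
\[
\Upsilon_a=g_{ab}\,g^{cd}\big(\Gamma(g)^b_{cd}-\Gamma(g_*)^b_{cd}\big)
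\]
and consider the reduced equations
\begin{equation}\label{reduced}
\cE(g,\Phi)-\delta_g^*\Upsilon=0,\qquad\cK(g,\Phi)=0.
\end{equation}
For $u=(g-g_*,\Phi-\Phi_*)$ they have the form \eqref{qlw}, with $\gamma=g_*$
and with the negligible source $F=(2\cE(g_*,\Phi_*),-\cK(g_*,\Phi_*))$. Fix
$T_*\leq0$ so that on $t\leq T_*$ we have $|g_*-g_0|\leq\eta_0$, $|F|\leq1$ and
$e^{2\lambda t}\leq\eta_0$.

Let $T_0\leq T_*$ be a time to be chosen. For $\tau<T_0$ let $u^\tau$ be the
solution with zero data at $t=\tau$. Let $T\leq T_0$ be the maximal time such
that $u^\tau$ exists and
\begin{equation}\label{boot}
E_{4,0}(t)\leq e^{2\lambda t}\quad\text{for all }\tau\leq t\leq T.
\end{equation}
On this interval \eqref{energy} applies. If $N$ exceeds the constant $C$ in
\eqref{energy}, we obtain
\begin{equation}\label{improve}
E_{k,\ell}(t)\leq C_{k,\ell,N}\int_{-\infty}^te^{C(t-t')}e^{Nt'}\,dt'
\leq C'_{k,\ell,N}\,e^{Nt}.
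\end{equation}
The constants do not depend on $\tau$ or $T_0$. Take $(k,\ell)=(4,0)$ and one
such $N\geq3\lambda$, and then choose $T_0$ so that
$C'_{4,0,N}e^{\lambda T_0}\leq\frac12$. Now \eqref{improve} improves
\eqref{boot} by a factor of two. Hence $T=T_0$ for every $\tau$.

Thus \eqref{improve} holds on $[\tau,T_0]$ for all $k,\ell$ and all large $N$.
The equation gives the same bounds for the higher time derivatives. By the
Arzel\`a--Ascoli theorem a sequence $u^\tau$, $\tau\to-\infty$, converges
locally smoothly. The limit is a negligible solution $u$ of \eqref{reduced} on
$(-\infty,T_0]\times X$. If $\Phi_*=0$, then $\Phi=0$ by uniqueness for each
$u^\tau$.

It remains to show that $\Upsilon=0$. Apply $\beta_g$ to the first equation in
\eqref{reduced} and use \eqref{bianchi} together with $\cK=0$. We get
\[
0=2\beta_g\delta_g^*\Upsilon=\Box_g\Upsilon+\Ric(g)\Upsilon.
\]
This is a linear wave equation, and $\Upsilon$ is negligible. Letting
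$t_1\to-\infty$ in \eqref{energy} gives $\Upsilon=0$. So $(g,\Phi)$ solves
\eqref{EKG}, and \eqref{asym} follows from Lemma \ref{L:appr}. Theorem
\ref{T:gen} is proved. \qed

\medskip

We record how the theorem will be used. Suppose that for every $r_*$ there is a
point $x_0$ with $r(x_0)>r_*$ such that $\cD[g,\Phi](t_0,x_0)>0$ for arbitrarily
negative times $t_0$. Given $\eta$, take such a $t_0$ so negative that
$\|(g-g_0,\Phi)(t)\|_{5,0}\leq\eta$ for $t\leq t_0$. Then the translates
\begin{equation}\label{shift}
(g_i,\Phi_i)(t)=(g,\Phi)(t-i),\qquad T_i=t_0+i,
\end{equation}
satisfy Definition \ref{D:unst} with $\delta=\cD[g,\Phi](t_0,x_0)$. Their
initial size is $O(e^{-\lambda i})$ in every norm.

\section{Kerr black hole}

In this section $d=0$ and $\mu>0$. After a reflection we may assume $0<a<M$.
The main task is the following linear result.

\begin{theorem}\label{T:modes}
Let $m$ be an integer with $am>(r_+^2+a^2)\mu$. Then $(\Box-\mu^2)\Psi=0$ has a
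nonzero solution $\Psi=e^{-i\omega t}\psi$, with $\psi\in\cS$ in the sector $m$,
$\im\omega>0$ and $\re\omega>0$.
\end{theorem}

The modes will be found among the weakly bound states, with $\omega$ close to
$\mu$, whose growth was predicted in \cite{Det}.

\subsection{The radial equation}
We use $E=\omega^2-\mu^2$ as a coordinate near $\omega=\mu$, so that $\im E>0$
means $\im\omega>0$. Let $l\geq m$. On the sector $m$, the operator
$-\Delta_{S^2}-a^2E\cos^2\theta$ has for small $E$ a simple eigenvalue
$\alpha(E)$ with $\alpha(0)=l(l+1)$. It is holomorphic in $E$ and real for real
$E$. Let $S$ be the corresponding eigenfunction, and put
\[
K=(r^2+a^2)\omega-am,\qquad V=\alpha+a^2\omega^2-2am\omega+\mu^2r^2.
\]
The function $e^{-i\omega v}S\,u(r)$ solves the Klein--Gordon equation if
\begin{equation}\label{ueq}
(\Delta u')'-2iKu'-(iK'+V)u=0.
\end{equation}
The exponents at $r_+$ are $0$ and $2iK(r_+)/\Delta'(r_+)$, and the second is
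purely imaginary at $E=0$. So for small $E$ there is a solution that is
analytic on $[r_0,\infty)$, equals $1$ at $r_+$, and is holomorphic in $E$.

For $r>r_+$ the substitution $y=\Delta^{1/2}\exp(-i\int K/\Delta)\,u$ turns
\eqref{ueq} into
\begin{equation}\label{yeq}
y''+Qy=0,\qquad Q=\frac{K^2+M^2-a^2}{\Delta^2}-\frac V\Delta.
\end{equation}
Let $y_H$ correspond to the analytic solution above. The function $Q$ is
holomorphic in $(1/r,E)$ near $(0,0)$, is real for real arguments, and
\begin{equation}\label{Qexp}
Q=E+\frac{2M(\mu^2+2E)}r+O(r^{-2}).
\end{equation}
At $E=0$ the flux $j=\im(y_H'\bar y_H)$ is constant. Its limit at $r_+$ is a
positive multiple of $-K(r_+)$. By our choice of $m$,
\begin{equation}\label{flux}
j>0.
\end{equation}

The next lemma says that $y_H$ is not purely outgoing at the threshold $E=0$.
Its proof uses multipliers of the kind employed in \cite{DRS}.

\begin{lemma}\label{L:thresh}
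If $l$ is large and $E=0$, then $y_H'/(i\sqrt Q\,y_H)$ does not tend to $1$ as
$r\to\infty$.
\end{lemma}

\begin{proof}
Suppose it does. Define $\xi\in\R$ by $d\xi/dr=r^{3/2}/\Delta$, and put
$Y=r^{3/4}\Delta^{-1/2}y_H$ and $\Lambda=l(l+1)$. Then $\im(Y_\xi\bar Y)=j$ and
$Y_{\xi\xi}+(p-\Lambda q)Y=0$, where
\[
q=\frac\Delta{r^3},\qquad
p=\frac{K^2-\Delta(V-\Lambda)}{r^3}
-\frac{3\Delta}4\Big(\frac{\Delta'}{r^4}-\frac{7\Delta}{4r^5}\Big).
\]
Since $\omega=\mu$, both $p$ and $q$ are polynomials in $1/r$, and they do not
depend on $l$. As $\xi\to\pm\infty$ we have $q\to0$ and $p\to k_\pm^2$, with
\[
k_+=\sqrt{2M}\,\mu,\qquad k_-=-K(r_+)r_+^{-3/2}>0.
\]
Moreover $Y_\xi/Y\to ik_\pm$. This holds at $-\infty$ by the definition of
$y_H$, and at $+\infty$ by assumption. Consequently
\begin{equation}\label{ends}
|Y_\xi|^2+(p-\Lambda q)|Y|^2\to2k_\pm j\quad\text{as }\xi\to\pm\infty.
\end{equation}

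As a function of $1/r$, $q$ is positive on $(0,1/r_+)$ and has simple zeros at
both ends. So there is $\xi_0>0$ such that $\xi q_\xi<0$ and
$|p_\xi|\leq C|q_\xi|$ for $|\xi|\geq\xi_0$. Let $f$ be smooth and
nondecreasing, with $f=\operatorname{sgn}\xi$ for $|\xi|\geq\xi_0$. Let
$\zeta\geq0$ be smooth, compactly supported, and so large on $[-\xi_0,\xi_0]$
that $\zeta\geq1$ there and $\Theta=\zeta q-(fq)_\xi$ is positive on all of
$\R$. The current
\[
J=f\big(|Y_\xi|^2+(p-\Lambda q)|Y|^2\big)+\zeta\re(Y_\xi\bar Y)
-\tfrac12\zeta_\xi|Y|^2
\]
satisfies
\[
J_\xi=(f_\xi+\zeta)|Y_\xi|^2
+\big(\Lambda\Theta+(fp)_\xi-\zeta p-\tfrac12\zeta_{\xi\xi}\big)|Y|^2.
\]
The last three terms in the second bracket are $O(\Theta)$. For large $\Lambda$
we therefore have $J_\xi\geq0$ everywhere, and on $[-\xi_0,\xi_0]$
\[
J_\xi\geq c\sqrt\Lambda\,|Y||Y_\xi|\geq c\sqrt\Lambda\,j.
\]
Integrating and using \eqref{ends}, we find
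$c\,\xi_0\sqrt\Lambda\,j\leq(k_++k_-)j$. By \eqref{flux} this is false for
large $\Lambda$.
\end{proof}

\subsection{Construction of growing modes}
Fix $l$ as in Lemma \ref{L:thresh}. By \eqref{Qexp} there are $r_1$ and
$\epsilon>0$ such that for $r\geq r_1$ and $|E|<\epsilon$,
\begin{equation}\label{Qsign}
\re\p_EQ\geq\tfrac12,\qquad\re(Q-E)\geq M\mu^2/r.
\end{equation}
Let $D^+=\{|E|<\epsilon,\ \im E>0\}$. Integrating the first inequality from the
real axis gives $\im Q\geq\frac12\im E$ on $D^+$.

For $E\notin[0,\epsilon)$, equation \eqref{yeq} has a solution $y_\infty$,
unique up to a factor, which decays exponentially with all its derivatives. It
can be chosen locally holomorphic in $E$, and real for $E<0$
\cite[Ch.~7]{Olv}. Put
\[
w(E)=\frac{y_\infty'}{y_\infty}(r_1),\qquad b(E)=\frac{y_H'}{y_H}(r_1).
\]
On $D^+$ we have $\im(y_\infty'\bar y_\infty)(r_1)=\int_{r_1}^\infty
\im Q\,|y_\infty|^2dr>0$. So $w$ is holomorphic there and $\im w>0$. By
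\eqref{flux}, after decreasing $\epsilon$, the function $b$ is holomorphic and
bounded on $|E|<\epsilon$, with $\im b\geq c>0$.

\begin{lemma}\label{L:ray}
We have $\liminf_{\eta\downarrow0}|w(i\eta)-b(0)|>0$.
\end{lemma}

\begin{proof}
For $E=i\eta$ and $r\geq r_1$, \eqref{Qexp} and \eqref{Qsign} give
\[
|Q|\geq M\mu^2/r,\qquad\im\sqrt Q>0,\qquad|Q'|\leq Cr^{-2},\qquad
|Q''|\leq Cr^{-3}.
\]
Hence $\int_r^\infty|Q^{-1/4}(Q^{-1/4})''|\leq Cr^{-1/2}$. The Liouville--Green
error bounds \cite[Ch.~6, \S11]{Olv} then yield
\[
y_\infty'/y_\infty=i\sqrt Q\,\big(1+O(r^{-1/2})\big)
\]
for large $r$, uniformly in $\eta$. Suppose that $w(i\eta)\to b(0)$ along a
sequence $\eta\to0$. Then $y_\infty/y_\infty(r_1)$ converges locally in $C^1$
to a multiple of $y_H(\cdot,0)$, which has no zeros by \eqref{flux}. The last
formula passes to the limit and contradicts Lemma \ref{L:thresh}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:modes}]
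It suffices to find $E\in D^+$ with $w(E)=b(E)$. For such $E$ the function $y_H$
decays exponentially. Since $v=t+r$ and $\int K/\Delta=\omega r+O(\log r)$, the
solution $e^{-i\omega v}S\,u$ is then of the required form.

Suppose that $w\neq b$ on $D^+$. Let $b^*(E)=\overline{b(\bar E)}$, so that
$\im b^*\leq-c$, and consider
\[
G=\frac{w-b}{w-b^*}=1+\frac{b^*-b}{w-b^*}.
\]
This function is bounded and has no zeros on $D^+$. It extends holomorphically
across $(-\epsilon,0)$, where $w$ is real or infinite, and $|G|=1$ there. We
shall estimate the argument of $G$ on this interval in two ways.

The function $\mathfrak h=-\log|G|$ is harmonic on $D^+$, is bounded below by
some $-C$, and vanishes on $(-\epsilon,0)$. By Lemma \ref{L:ray} it is bounded
at the points $i\eta$ for small $\eta$. Harnack's inequality for
$\mathfrak h+C$ shows that it is also bounded at the points $-\eta+i\eta/4$.
Apply the Poisson formula on the half-disc with center $-\eta$ and radius
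$\eta/2$. The kernel of the point $-\eta+i\eta/4$ on the arc is comparable to
$\sin\vartheta$. Since $\mathfrak h\geq-C$, it follows that
\[
\int_0^\pi\big|\mathfrak h(-\eta+\tfrac12\eta e^{i\vartheta})\big|
\sin\vartheta\,d\vartheta\leq C'.
\]
The normal derivative of $\mathfrak h$ at $-\eta$ equals $4/(\pi\eta)$ times
the same integral without the absolute value. So it is $O(1/\eta)$. By the
Cauchy--Riemann equations, a continuous branch of the argument satisfies
\begin{equation}\label{slow}
|\arg G(-\eta)|=O\big(\log(1/\eta)\big).
\end{equation}

On the other hand, for $E=-\eta$ write
$(y_\infty,y_\infty')=\rho(\sin\vartheta,\cos\vartheta)$ with $\rho>0$. We take
$\vartheta(r,\eta)$ continuous, and in $(\pi/2,\pi)$ for large $r$. By
\eqref{Qsign} we have $Q\geq\eta$ for $M\mu^2/(4\eta)\leq r\leq M\mu^2/(2\eta)$.
By Sturm's theorem, $y_\infty$ has at least $c\eta^{-1/2}$ zeros in
$(r_1,\infty)$ when $\eta$ is small. At each zero $\p_r\vartheta=1$. Hence
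$\vartheta(r_1,\eta)\leq\pi-c\eta^{-1/2}$.

Now $\arg G=2\arg(\cos\vartheta-b\sin\vartheta)$ at $r=r_1$. The segment from
$b$ to $i$ lies in the upper half plane. Therefore the segment from
$\cos\vartheta-b\sin\vartheta$ to $e^{-i\vartheta}$ avoids zero, and so
$\arg G=-2\vartheta+O(1)$. Thus $\arg G(-\eta)\geq c\eta^{-1/2}-C$, which
contradicts \eqref{slow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:kerr}]
Apply Theorem \ref{T:gen} to the mode $e^{-i\omega t}(0,\psi)$ of Theorem
\ref{T:modes}, for which $\lambda=\im\omega$. The radial factor is analytic, so
there are points $x_0$ with arbitrarily large $r$ and $\psi(x_0)\neq0$. Since
$\re\omega\neq0$, the number $e^{-i\omega t_0}\psi(x_0)$ is real for
arbitrarily negative $t_0$. At those times \eqref{asym} gives
\[
|\Phi(t_0,x_0)|\geq e^{\lambda t_0}|\psi(x_0)|-Ce^{3\lambda t_0/2},
\]
which is positive once $t_0$ is sufficiently negative. We conclude by
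\eqref{shift}.
\end{proof}

\section{Black string}

Now $d=1$, $a=0$ and $\Phi=0$. Let $t_S$ be the Schwarzschild time and
$r^\star=v-t_S$ the tortoise coordinate. We use the following linear result.

\begin{theorem}[Collingbourne {\cite[Theorem 1.1]{Col}}]\label{T:col}
Let $R>4M$. There are $\lambda>0$, $\kappa=n/R$ with
$n\in\mathbb{Z}\setminus\{0\}$, and a nonzero solution of $\Ric'h=0$ on $r>2M$
of the form
\[
h=e^{\lambda t_S+i\kappa z}\big(H_{tt}\,dt_S^2+2H_{tr}\,dt_S\,dr+H_{rr}\,dr^2
+H_{\theta\theta}\,g_{S^2}\big),
\]
with coefficients depending only on $r$. It is traceless and divergence free,
extends smoothly to the future horizon in ingoing coordinates, and decays
exponentially as $r\to\infty$.
\end{theorem}

\begin{lemma}\label{L:string}
The solution $h$ extends to a growing mode on $\R\times X$, and the zeros of
$H_{\theta\theta}$ in $r>2M$ are isolated.
\end{lemma}

\begin{proof}
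Write $h=e^{\lambda t}H$. By \eqref{lin} we have $Lh=0$. By \eqref{red} and
spherical symmetry, the vector $y(r)$ of components of $H$ in ingoing
coordinates solves a system $\Delta y''+A(r)y'+C(r)y=0$ with coefficients
analytic for $r>0$. For the pair $(y,\Delta y')$ this is a first order system
with a simple pole at $2M$. At such a point formal power series solutions
converge \cite[Ch.~4]{CL}, and solutions vanishing to infinite order are zero.
So $y$ is analytic at $2M$ and continues analytically to $[r_0,\infty)$. The
equation $\Ric'h=0$ persists by analyticity. Elliptic estimates give the decay
of the derivatives, and thus $H\in\cS$.

It remains to exclude $H_{\theta\theta}\equiv0$. In that case tracelessness
gives $h=h_{uu}du^2+h_{vv}dv^2$, where $u=t_S-r^\star$. The divergence
condition in the coordinates $(u,v)$ reads
$\p_v(r^2h_{uu})=\p_u(r^2h_{vv})=0$. Therefore
\[
r^2h_{vv}=c_1e^{\lambda v+i\kappa z},\qquad
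r^2h_{uu}=c_2e^{\lambda u+i\kappa z}.
\]
Decay at infinity forces $c_1=0$. At fixed $v$ we have $u\to+\infty$ as
$r\to2M$, so regularity at the horizon forces $c_2=0$. This contradicts
$h\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:string}]
Let $g$ be the vacuum solution given by Theorem \ref{T:gen} for the mode
$(h,0)$. By Lemma \ref{L:string} there are points $x_0$ with arbitrarily large
$r$ at which $e^{i\kappa z}H_{\theta\theta}$ is real and nonzero. Put
$\epsilon=e^{\lambda t}$.

Split the two-forms at $x_0$ into the six-dimensional space of those without a
factor $dz$, and the four-dimensional space of those of the form
$\alpha\wedge dz$. The curvature operator of $g_0$ vanishes on the second
space. On the first it is an invertible matrix $\mathsf A$, whose eigenvalues
have moduli $M/r^3$ and $2M/r^3$. Neither $h$ nor the background curvature has
a $z$ component. So the first variation of $R_{azbz}$ is
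\[
-\tfrac12\p_z^2\re h_{ab}=\tfrac12\kappa^2\re h_{ab}.
\]
By \eqref{asym}, as $t\to-\infty$ the curvature operator of $g$ at $(t,x_0)$
has, up to a sign convention, the block form
\[
\begin{pmatrix}\mathsf A+O(\epsilon)&O(\epsilon)\\
O(\epsilon)&\epsilon\mathsf B+O(\epsilon^{3/2})\end{pmatrix},
\qquad\mathsf B^a{}_b=\tfrac12\kappa^2\re H^a{}_b(x_0).
\]
Six of its eigenvalues tend to those of $\mathsf A$. Taking the Schur
complement shows that the other four, divided by $\epsilon$, tend to the
eigenvalues of $\mathsf B$. The tangent plane of the sphere is an eigenspace of
$\mathsf B$, with a nonzero eigenvalue by the choice of $x_0$. Hence
$\cD[g,0](t,x_0)\geq ce^{\lambda t}$ for all sufficiently negative $t$, and we
conclude by \eqref{shift}.
\end{proof}

\begin{remark}
The perturbations in \eqref{shift} decay faster than any power of $r$, so they
leave the ADM mass and angular momentum unchanged. Theorem \ref{T:gen} applies
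to any growing mode of a subextremal Kerr string as well, whether or not it is
the fastest one. The results concern the onset of the instability. The size
$\delta$ is independent of the size of the data but may be small, the data are
not claimed to be generic, and nothing is asserted about times later than
$T_i$. In particular, the saturation of the scalar cloud and the pinching of
the string observed in \cite{LP} are not addressed.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CS} O. Chodosh and Y. Shlapentokh-Rothman, \emph{Time-periodic
Einstein--Klein--Gordon bifurcations of Kerr}, Comm. Math. Phys. 356 (2017).

\bibitem{CL} E. A. Coddington and N. Levinson, \emph{Theory of Ordinary
Differential Equations}, McGraw-Hill, 1955.

\bibitem{Col} S. C. Collingbourne, \emph{The Gregory--Laflamme instability of
the Schwarzschild black string exterior}, J. Math. Phys. 62 (2021).

\bibitem{DHR} M. Dafermos, G. Holzegel and I. Rodnianski, \emph{A scattering
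theory construction of dynamical vacuum black holes}, J. Differential Geom. 126
(2024).

\bibitem{DR} M. Dafermos and I. Rodnianski, \emph{Lectures on black holes and
linear waves}, Clay Math. Proc. 17, Amer. Math. Soc., 2013.

\bibitem{DRS} M. Dafermos, I. Rodnianski and Y. Shlapentokh-Rothman,
\emph{Decay for solutions of the wave equation on Kerr exterior spacetimes III:
the full subextremal case $|a|<M$}, Ann. of Math. 183 (2016).

\bibitem{DDR} T. Damour, N. Deruelle and R. Ruffini, \emph{On quantum
resonances in stationary geometries}, Lett. Nuovo Cimento 15 (1976).

\bibitem{Det} S. Detweiler, \emph{Klein--Gordon equation and rotating black
holes}, Phys. Rev. D 22 (1980).

\bibitem{DM} T. Duyckaerts and F. Merle, \emph{Dynamic of threshold solutions
for energy-critical NLS}, Geom. Funct. Anal. 18 (2009).

\bibitem{EP} W. E. East and F. Pretorius, \emph{Superradiant instability and
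backreaction of massive vector fields around Kerr black holes}, Phys. Rev.
Lett. 119 (2017).

\bibitem{FMR} P. Figueras, K. Murata and H. S. Reall, \emph{Black hole
instabilities and local Penrose inequalities}, Classical Quantum Gravity 28
(2011).

\bibitem{FPS} S. Friedlander, N. Pavlovi\'c and R. Shvydkoy, \emph{Nonlinear
instability for the Navier--Stokes equations}, Comm. Math. Phys. 264 (2006).

\bibitem{GL} R. Gregory and R. Laflamme, \emph{Black strings and $p$-branes are
unstable}, Phys. Rev. Lett. 70 (1993).

\bibitem{Gre} E. Grenier, \emph{On the nonlinear instability of Euler and
Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).

\bibitem{GS} Y. Guo and W. A. Strauss, \emph{Instability of periodic BGK
equilibria}, Comm. Pure Appl. Math. 48 (1995).

\bibitem{Hin} P. Hintz, \emph{Black hole gluing in de Sitter space}, Comm.
Partial Differential Equations 46 (2021).

\bibitem{HW} S. Hollands and R. M. Wald, \emph{Stability of black holes and
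black branes}, Comm. Math. Phys. 321 (2013).

\bibitem{Hor} L. H\"ormander, \emph{Lectures on Nonlinear Hyperbolic
Differential Equations}, Springer, 1997.

\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators},
Springer, 1976.

\bibitem{KS} S. Klainerman and J. Szeftel, \emph{Kerr stability for small
angular momentum}, Pure Appl. Math. Q. 19 (2023).

\bibitem{LP} L. Lehner and F. Pretorius, \emph{Black strings, low viscosity
fluids, and violation of cosmic censorship}, Phys. Rev. Lett. 105 (2010).

\bibitem{Olv} F. W. J. Olver, \emph{Asymptotics and Special Functions},
Academic Press, 1974.

\bibitem{PT} W. H. Press and S. A. Teukolsky, \emph{Floating orbits,
superradiant scattering and the black-hole bomb}, Nature 238 (1972).

\bibitem{SR} Y. Shlapentokh-Rothman, \emph{Exponentially growing finite energy
solutions for the Klein--Gordon equation on sub-extremal Kerr spacetimes},
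Comm. Math. Phys. 329 (2014).

\bibitem{Vas} A. Vasy, \emph{Microlocal analysis of asymptotically hyperbolic
and Kerr--de Sitter spaces}, Invent. Math. 194 (2013).

\bibitem{War} C. M. Warnick, \emph{On quasinormal modes of asymptotically
anti-de Sitter black holes}, Comm. Math. Phys. 333 (2015).

\bibitem{ZE} T. J. M. Zouros and D. M. Eardley, \emph{Instabilities of massive
scalar perturbations of a rotating black hole}, Ann. Physics 118 (1979).

\end{thebibliography}

\end{document}
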